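\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\hl}{\widehat{\lambda}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
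\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title[Detection limits with general bulk]{Detection limits for principal components in random effects models with general bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much the sample eigenvalues reveal about principal components in high dimensions, when the population spectrum is arbitrary. We work in the balanced one-way random effects model with unknown residual covariance, and the sample covariance matrix is included as a special case. We show that the sample eigenvalues form a Gaussian shift experiment in the limit. The log-likelihood ratio is asymptotically a linear spectral statistic, and its variance is given in closed form by the Riemann map of a planar region determined by the bulk. This yields the sharp detection threshold and the optimal power below it, both previously known only for an isotropic bulk. The proofs do not evaluate the likelihood. They rest on two general tools: a Cram\'er--Rao inequality summed over cycles, and a conformal formula for the reproducing kernel that it defines.
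\end{abstract}

\maketitle

\section{Introduction}

In high-dimensional principal components analysis (PCA), a population eigenvalue produces an outlying sample eigenvalue only if it lies far enough from the rest of the spectrum \cite{Joh01,BBP05,BY12}. Whether a weaker component can be found in some other way is a question about the likelihood of the sample eigenvalues. For low-rank perturbations of the identity, it was answered in \cite{OMH13,OMH14}. Below the outlier threshold, the null and alternative laws are contiguous, the log-likelihood ratio is asymptotically Gaussian, and a linear spectral statistic gives the most powerful test. These results were extended in \cite{JO20} to the other classical ensembles of \cite{Jam64}; see also \cite{PWBM18,BM18,HPT26}. All of these works assume an isotropic population bulk.

This assumption is seldom realistic, particularly for the variance components of a mixed effects model. For general bulks, the spectral law of MANOVA estimators was found in \cite{FJ19}, the limits of their outliers were found by Fan, Sun and Wang \cite{FSW21}, and shrinkage corrections were proposed in \cite{XJ26}. These results describe particular estimators, and do not say what the best procedure can achieve. For a sample covariance matrix with general bulk, Dobriban \cite{Dob17} characterized the most powerful linear spectral statistic by an integral equation. That work left open whether its power stays below one for a subcritical spike, and it did not address whether other statistics can do better.

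Our main results answer both questions. They apply to every bulk law with compact support in $(0,\infty)$, and also to the one-way random effects model with an arbitrary unknown residual covariance. We associate to the bulk a region $D \subset \C$. If population eigenvalues are moved by a bounded total amount within $D$, then the log-likelihood ratio is asymptotically Gaussian and is approximated by linear spectral statistics. If an eigenvalue is moved across the exterior of $D$, then the change can be detected consistently. The optimal power in the first case is an explicit function of the Riemann map of $D$. We state these results in Section \ref{sec:results} and discuss them in Section \ref{sec:PCA}.

The density of the sample eigenvalues is an integral over the orthogonal group. For an isotropic bulk, the likelihood ratio is an integral of bounded rank, which can be evaluated by contour methods. For a general bulk, it is a ratio of two integrals of full rank. Their logarithms are of order $p^2$ in dimension $p$. Large deviations theory gives them to within $o(p^2)$ \cite{GZ02}, whereas we need their difference to within $o(1)$. We therefore argue differently. For any function of the sample eigenvalues, invariance turns a derivative of its mean along a cycle of off-diagonal covariance entries into a divided difference of its gradient in the eigenvalues. Summing over cycles gives a variance bound that is asymptotically sharp. We describe this in Section \ref{sec:tools}.

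Variance bounds from higher derivatives of a likelihood go back to \cite{Bha46}. Cycle statistics were used to study contiguity in \cite{Jan95,BM18}, and to estimate spectral moments in \cite{KV17}. In contrast to \cite{Jan95,BM18}, our cycles are written in the unobserved population eigenbasis, and no second moment of a likelihood ratio is computed. The region $D$ is of the type that arises in free subordination \cite{Bia97,Bia98}, and the kernel that we obtain is familiar from conformal restriction \cite{LSW03}.

\section{Likelihood results in the random effects model}\label{sec:results}

Consider $p$ traits measured on $n_1+1$ groups of $J$ individuals,
\begin{equation}\label{eq:model}
Y_{ik}=\beta+\xi_i+e_{ik} \in \R^p, \qquad \xi_i \sim \N(0,\Sigma_1), \quad e_{ik} \sim \N(0,\Sigma_2),
\end{equation}
where all random effects are independent. For $J=2$, this is the twin design used as the main example in \cite{FSW21}. Set $n_2=(n_1+1)(J-1)$. The between-group and within-group mean squares $S_1,S_2$ are independent, with Wishart laws
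\begin{equation}\label{eq:wishart}
n_1S_1 \sim \mathcal{W}_p(n_1,\Gamma_1), \qquad n_2S_2 \sim \mathcal{W}_p(n_2,\Gamma_2),
\end{equation}
where $\Gamma_1=\Sigma_2+J\Sigma_1$ and $\Gamma_2=\Sigma_2$. We use only (\ref{eq:wishart}), so $n_1,n_2,\Gamma_1,\Gamma_2$ may be arbitrary. We also allow $n_2=\infty$, meaning that $S_2=\Gamma_2$ is known. With $\Gamma_2=\Id$, this is ordinary PCA for the sample covariance matrix $S_1$.

The \emph{population roots} $\lambda=(\lambda_1,\ldots,\lambda_p)$ are the eigenvalues of $\Gamma_2^{-1}\Gamma_1$, and the \emph{sample roots} $\hl$ are those of $S_2^{-1}S_1$. In (\ref{eq:model}), the numbers $(\lambda_j-1)/J$ are the eigenvalues of $\Sigma_2^{-1}\Sigma_1$, which define the principal components of heritability \cite{OR99}. The law of $\hl$ depends only on $\lambda$, and we denote it by $\P_\lambda$.

If $\Sigma_2$ is unknown, then testing problems about $\lambda$ are invariant under translations and invertible linear maps of the traits. Every invariant test may be replaced by a function of $\hl$ with the same power \cite{Jam64,JO20}. If $\Sigma_2$ is known, the linear maps are restricted to the compact group that preserves it. Averaging over this group shows that the best function of $\hl$ is then maximin among all translation-invariant tests.

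\subsection{Model assumptions}

\begin{assumption}\label{a:asymp}
As $p \to \infty$,
\begin{itemize}
\item $p/n_1 \to \gamma_1 \in (0,\infty)$;
\item either $p/n_2 \to \gamma_2 \in (0,1)$, or $n_2=\infty$ and we set $\gamma_2=0$;
\item all $\lambda_j$ belong to a fixed compact interval in $(0,\infty)$, and $p^{-1}\sum_j \delta_{\lambda_j} \to H$ weakly.
\end{itemize}
\end{assumption}

No regularity is required of the bulk law $H$, and the roots need not converge to its support.

\subsection{The subcritical region}

For $\omega \in \C$, let $\varrho(\omega) \in (0,\infty]$ be the largest eigenvalue of
\begin{equation}\label{eq:M}
M(\omega)=\int \frac{1}{|\omega-x|^2}
\begin{pmatrix} \gamma_1x^2 & \sqrt{\gamma_1\gamma_2}\,x|\omega| \\ \sqrt{\gamma_1\gamma_2}\,x|\omega| & \gamma_2|\omega|^2 \end{pmatrix} dH(x),
\end{equation}
with $\varrho(\omega)=\infty$ if the integral diverges. Define the \emph{subcritical region}
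\[D=\{\omega \in \C:\varrho(\omega)>1\}.\]
Define also, outside $\supp(H)$,
\begin{equation}\label{eq:psi}
A(\omega)=1+\gamma_1\int \frac{x\,dH(x)}{\omega-x}, \qquad
B(\omega)=1-\gamma_2\int \frac{\omega\,dH(x)}{\omega-x}, \qquad
\psi(\omega)=\frac{\omega A(\omega)}{B(\omega)}.
\end{equation}
When $\gamma_2=0$, we have $\psi'=1-\varrho$ on $\R \setminus \supp(H)$. In this case $\varrho(\theta)<1$ is the usual condition for a spike $\theta$ to produce an outlier, and $\psi(\theta)$ is its location \cite{BY12}.

\begin{lemma}\label{lem:geometry}
The set $D$ is open, bounded and symmetric about $\R$, and its components are simply connected.
\end{lemma}

The proof is in Appendix \ref{app:kernel}. A component $\Omega$ of $D$ that meets $\R$ therefore does so in an interval. Let $\varphi$ map $\Omega \cap \C^+$ conformally onto $\C^+$, and choose it so that its extension by reflection is finite on $\Omega \cap \R$. For $x,y \in D \cap \R$, set
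\begin{equation}\label{eq:K}
K(x,y)=\frac{1}{2}\left(\frac{1}{(x-y)^2}-\frac{\varphi'(x)\varphi'(y)}{(\varphi(x)-\varphi(y))^2}\right).
\end{equation}
The second term is omitted if $x$ and $y$ lie in different components. The singularity at $x=y$ is removable, and $K$ does not depend on the choice of $\varphi$.

\subsection{Limits of likelihood ratios}

We compare $\lambda$ with a second sequence of roots $\lambda'$. Define a signed measure $\Delta_p$ by
\[\int u\,d\Delta_p=\sum_{j=1}^p \int_{\lambda_j}^{\lambda_j'} u(x)\,dx.\]

\begin{assumption}\label{a:alt}
There is a compact set $\mathcal{A} \subset D \cap (0,\infty)$ that contains the segment from $\lambda_j$ to $\lambda_j'$ whenever $\lambda_j \neq \lambda_j'$. Moreover, $\sum_j |\lambda_j'-\lambda_j|$ is bounded, and $\Delta_p \to \Delta$ weakly.
\end{assumption}

This covers any fixed number of subcritical spikes, which may lie above, below or inside the bulk. It also covers perturbations $\lambda_j'=\lambda_j+u(\lambda_j)/p$ of the bulk itself, for continuous $u$ with compact support in $D \cap (0,\infty)$. For a function $f$, write
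\[\Xi(f)=\sum_j f(\hl_j)-\E_\lambda \sum_j f(\hl_j).\]

\begin{theorem}\label{thm:LAN}
Suppose Assumptions \ref{a:asymp} and \ref{a:alt} hold, and let $\sigma^2=\iint K\,d\Delta\,d\Delta$. Then under $\P_\lambda$,
\[\log \frac{d\P_{\lambda'}}{d\P_\lambda} \Rightarrow \N(-\sigma^2/2,\,\sigma^2).\]
There are polynomials $f_1,f_2,\ldots$, depending only on $(H,\gamma_1,\gamma_2,\Delta)$, such that for every $\eta>0$,
\begin{equation}\label{eq:LANapprox}
\lim_{m \to \infty} \limsup_{p \to \infty} \P_\lambda\left[\,\left|\log \frac{d\P_{\lambda'}}{d\P_\lambda}-\Xi(f_m)+\frac{\sigma^2}{2}\right|>\eta\right]=0.
\end{equation}
For finitely many alternatives the limit is jointly Gaussian, and the covariance for limit measures $\Delta,\widetilde{\Delta}$ is $\iint K\,d\Delta\,d\widetilde{\Delta}$.
\end{theorem}

By Le Cam's first and third lemmas \cite[Chapter 6]{vdV98}, the sequences $\P_\lambda$ and $\P_{\lambda'}$ are mutually contiguous. The largest asymptotic power of a level-$\alpha$ test based on $\hl$ is
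\begin{equation}\label{eq:power}
\Phi\big(\sigma-\Phi^{-1}(1-\alpha)\big),
\end{equation}
where $\Phi$ is the standard normal distribution function. Tests based on $\Xi(f_m)$ approach this power as $m \to \infty$.

For a single spike, we obtain the following dichotomy.

\begin{theorem}\label{thm:spike}
Suppose Assumption \ref{a:asymp} holds, and $\lambda,\lambda'$ agree except that $\lambda_1=\theta_0$ and $\lambda_1'=\theta_1$, for fixed distinct $\theta_0,\theta_1>0$. Let $I$ be the closed segment between $\theta_0$ and $\theta_1$.
\begin{enumerate}
\item[(a)] If $I \subset D$, then $\P_\lambda$ and $\P_{\lambda'}$ are mutually contiguous, and the optimal power is (\ref{eq:power}) with
\begin{equation}\label{eq:sigma}
\sigma^2=\frac{1}{2}\log \frac{(\varphi(\theta_1)-\varphi(\theta_0))^2}{\varphi'(\theta_0)\,\varphi'(\theta_1)\,(\theta_1-\theta_0)^2}.
\end{equation}
\item[(b)] If $I$ contains a point $x \notin \supp(H)$ with $\varrho(x)<1$, then the total variation distance between $\P_\lambda$ and $\P_{\lambda'}$ tends to $1$.
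\end{enumerate}
\end{theorem}

\section{Implications for principal components analysis}\label{sec:PCA}

\subsection{Qualitative phenomena}

\emph{The outlier threshold cannot be improved.} For $\gamma_2=0$, the threshold in Theorem \ref{thm:spike} is the one at which an outlier appears. Below it, no test detects the spike consistently over all eigenvector orientations, and no estimator recovers its value consistently. This is so even if every other population eigenvalue is known exactly.

\emph{Linear spectral statistics lose no information.} By (\ref{eq:LANapprox}), optimizing over linear spectral statistics, as in \cite{Dob17}, gives the optimal power among all functions of the sample roots. For subcritical spikes this power is below one, and (\ref{eq:sigma}) evaluates it without solving an integral equation.

\emph{The bulk matters only through $D$.} As a check, take $H=\delta_1$ and set $r^2=\gamma_1+\gamma_2-\gamma_1\gamma_2$. Then $D$ is the disc with center $1/(1-\gamma_2)$ and radius $r/(1-\gamma_2)$. We may take $\varphi=\chi/(1+\chi^2)$ with $\chi(\omega)=((1-\gamma_2)\omega-1)/r$. For $\theta_0=1$ and $\theta_1=1+s$, formula (\ref{eq:sigma}) becomes
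\[\sigma^2=-\frac{1}{2}\log\left(1-\frac{r^2s^2}{(\gamma_1+\gamma_2+\gamma_2s)^2}\right).\]
This is the variance found in \cite{OMH13} for $\gamma_2=0$ and in \cite{JO20} for $\gamma_2>0$.

\subsection{Other designs}

Our results give an upper bound on power in every Gaussian mixed model.

\begin{corollary}
Let $Y=X\beta+U_1\xi_1+\cdots+U_k\xi_k$, where the matrices $\xi_r$ are independent and $\xi_r$ has $n_r$ i.i.d.\ $\N(0,\Sigma_r)$ rows. Suppose all parameters other than $\Sigma_1$ are known. Let $\lambda,\lambda'$ satisfy Assumptions \ref{a:asymp} and \ref{a:alt} with $\gamma_2=0$. If a test has level $\alpha$ for all $\Sigma_1$ with spectrum $\lambda$, then its minimum power over $\Sigma_1$ with spectrum $\lambda'$ is asymptotically at most (\ref{eq:power}).
\end{corollary}
\begin{proof}
Conditioning on $\xi_1$ turns the test into a randomized test based on $\xi_1$. Averaging over rotations of the rows and columns of $\xi_1$ turns it into a function of the eigenvalues of $\xi_1^\sT \xi_1$. Neither step raises the level or lowers the minimum power.
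\end{proof}

We do not claim that this bound is attained. In unbalanced designs, or with more than two strata, the maximal invariant is in general not the spectrum of a single matrix, and the exact threshold remains open. We also do not treat critical spikes or non-Gaussian data.

\section{Information inequalities for invariant statistics}\label{sec:tools}

This section states the general results behind Theorem \ref{thm:LAN}. Their proofs are in Appendices \ref{app:cycle}, \ref{app:analytic} and \ref{app:kernel}.

Let $\Lambda=\diag(\lambda)$. We realize $\P_\lambda$ from $n_1$ rows with law $\N(0,\Lambda)$ and, if $n_2<\infty$, from $n_2$ further rows with law $\N(0,\Id)$. Let $\dot{s}_j$ be the score of these data for the parameter $\lambda_j$. The score of $\P_\lambda$ is then $s_j=\E_\lambda[\dot{s}_j \mid \hl\,]$. For a square-integrable statistic $T=T(\hl)$, we write
\[h_j=\E_\lambda[Ts_j].\]
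This equals $\partial_{\lambda_j}\E_\lambda T$ when $T$ is bounded, or is a polynomial linear spectral statistic and $p$ is large.

\subsection{A Cram\'er--Rao inequality over cycles}

A \emph{word} of length $\ell$ is a sequence $w=(j_1,\e_1,\ldots,j_\ell,\e_\ell)$ with $j_a \in \{1,\ldots,p\}$ and $\e_a \in \{0,1\}$. We view it as a cycle whose edge from $j_a$ to $j_{a+1}$ has type $\e_a$, where $j_{\ell+1}=j_1$. If $n_2=\infty$, only type $0$ is allowed. A word is \emph{simple} if its indices are distinct. Writing $x_a=\lambda_{j_a}$ and $|\e|=\sum_a \e_a$, define
\[r_w(t)=\frac{t^{|\e|}}{\prod_{a}(t-x_a)}, \qquad
m(w)=\prod_{a:\,\e_a=0}\frac{x_ax_{a+1}}{n_1}\prod_{a:\,\e_a=1}\frac{1}{n_2}.\]
Suppose the $\lambda_j$ are distinct. For a rational function $r$ whose poles are simple and lie among them, set
\[h(r)=\sum_j h_j \Res_{\lambda_j} r.\]
Thus $h(r_w)$ is the divided difference of the values $x_a^{|\e|}h_{j_a}$ at the nodes $x_a$.

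\begin{theorem}[Cycle inequality]\label{thm:cycle}
Let $\lambda_1,\ldots,\lambda_p>0$ be distinct, let $n_2 \geq p$, and put $n=\min(n_1,n_2)$. For every square-integrable $T=T(\hl)$,
\[\sum_{\ell=1}^p \frac{2}{\ell}\Big(1+\frac{2\ell}{n}\Big)^{-\ell} \sum_{\substack{w \text{ simple}\\ \text{of length } \ell}} m(w)\,h(r_w)^2 \leq \Var_\lambda(T).\]
\end{theorem}

The term $\ell=1$ is essentially the classical Cram\'er--Rao bound. In high dimensions, the terms of each fixed length contribute at the same order.

\subsection{Analytic extension of the gradient}

Let $G$ be a finite measure with compact support in $(0,\infty)$, and let $F$ be holomorphic near this support. Denote divided differences by $F[x_1,\ldots,x_\ell]$. Set $\kappa_0(x,y)=\gamma_1xy$ and $\kappa_1(x,y)=\gamma_2$. The limiting form of the sum in Theorem \ref{thm:cycle} is
\begin{equation}\label{eq:norm}
\|F\|_G^2=\sum_{\ell \geq 1}\frac{2}{\ell}\sum_{\e \in \{0,1\}^\ell}\int \big|(t^{|\e|}F)[x_1,\ldots,x_\ell]\big|^2 \prod_{a=1}^\ell \kappa_{\e_a}(x_a,x_{a+1})\,dG^{\otimes \ell}(x).
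\end{equation}
This is increasing in $G$. We call $F$ \emph{real} if $F(\bar{\omega})=\overline{F(\omega)}$, and we write $\langle \cdot,\cdot \rangle_G$ for the inner product on real functions associated with (\ref{eq:norm}).

\begin{theorem}\label{thm:analytic}
Suppose Assumption \ref{a:asymp} holds, $|\lambda_i-\lambda_j| \geq p^{-10}$ for $i \neq j$, and $\Var_\lambda(T) \leq 1$, where $T$ may depend on $p$. Then every subsequence has a further subsequence along which, for some real holomorphic $F$ on $D$,
\begin{enumerate}
\item[(a)] $h_j-F(\lambda_j) \to 0$, uniformly for $\lambda_j$ in compact subsets of $D$;
\item[(b)] $\|F\|_G \leq 1$ for every measure $G \leq H$ with compact support in $D$.
\end{enumerate}
\end{theorem}

\subsection{The reproducing kernel}

Suppose $\gamma_2G(\R)<1$. Define $\varrho_G$, $D_G$ and $\psi_G$ as in Section \ref{sec:results}, with $G$ in place of $H$. For a real polynomial $f$, expand at infinity
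\begin{equation}\label{eq:faber}
f \circ \psi_G=\bP+g, \qquad \bP \text{ a polynomial}, \quad g(\omega)=O(1/\omega),
\end{equation}
and set $P_f=\bP'$. Since $\psi_G(\omega) \sim \omega/(1-\gamma_2G(\R))$, the map $f \mapsto P_f$ is a linear bijection from real polynomials with $f(0)=0$ onto all real polynomials.

\begin{lemma}\label{lem:contour}
For real polynomials $f$ and $F$, integrating over a large circle,
\[\langle P_f,F \rangle_G=\frac{1}{\pi i}\oint g(\omega)F(\omega)\,d\omega.\]
\end{lemma}

\begin{theorem}\label{thm:kernel}
Let $x_1,\ldots,x_m \in D \cap \R$ and $c_1,\ldots,c_m \in \R$. Then $\varsigma^2=\sum_{i,j}c_ic_jK(x_i,x_j)$ is nonnegative, and the following hold.
\begin{enumerate}
\item[(a)] If $F$ is real and holomorphic on $D$ and satisfies Theorem \ref{thm:analytic}(b), then $|\sum_i c_iF(x_i)| \leq \varsigma$.
\item[(b)] The supremum of $\sum_i c_iP(x_i)$ over real polynomials with $\|P\|_H \leq 1$ equals $\varsigma$.
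\end{enumerate}
\end{theorem}

Let $\mathcal{V}$ be the completion of the real polynomials in $\|\cdot\|_H$. By part (b) and polarization, for each $x \in D \cap \R$ there is $\sk_x \in \mathcal{V}$ such that
\begin{equation}\label{eq:riesz}
\langle P,\sk_x \rangle_H=P(x) \text{ for all real polynomials } P, \qquad \langle \sk_x,\sk_y \rangle_H=K(x,y).
\end{equation}
As $K$ is continuous, so is the map $x \mapsto \sk_x$.

\section{Analysis of the random effects model}\label{sec:proof}

We now prove Theorems \ref{thm:LAN} and \ref{thm:spike}. Theorems \ref{thm:analytic} and \ref{thm:kernel} bound the Fisher information from above, and linear spectral statistics attain this bound. It follows that each score is close to such a statistic, and we then integrate the scores along a path from $\lambda$ to $\lambda'$. Throughout, Assumption \ref{a:asymp} holds, and norms and $P_f$ refer to $G=H$.

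\subsection{Linear spectral statistics}

For a real polynomial $P$, let $T(P)=\sum_j f(\hl_j)$, where $P_f=P$ and $f(0)=0$. The next lemma collects known asymptotics in our notation.

\begin{lemma}\label{lem:LSS}
For every real polynomial $P$,
\begin{enumerate}
\item[(a)] $T(P)-\E_\lambda T(P) \Rightarrow \N(0,\|P\|^2)$, and $\Var_\lambda T(P) \to \|P\|^2$;
\item[(b)] $\max_j |\partial_{\lambda_j}\E_\lambda T(P)-P(\lambda_j)| \to 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V_1,V_2$ be independent sample covariance matrices with identity population covariance and sample sizes $n_1,n_2$, taking $V_2=\Id$ if $n_2=\infty$. Conditioning on $V_2$ shows that $\hl$ has the law of the spectrum of
\[S=\Lambda^{1/2}R\Lambda^{1/2}, \qquad R=V_2^{-1/2}V_1V_2^{-1/2}.\]
The norms of $V_1$, $V_2$ and $V_2^{-1}$ are almost surely bounded for large $p$, as are their moments of any fixed order.

(a) By \cite[Theorem 1.1]{BS04} for $\gamma_2=0$ and \cite{ZBY17} for $\gamma_2>0$, the statistic $\Tr f(S)$ minus a deterministic centering is asymptotically normal. After the substitution $z=\psi(\omega)$, the variance in these results reads
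\[-\frac{1}{2\pi^2}\oint\!\!\oint \frac{f(\psi(\omega))f(\psi(\zeta))}{(\omega-\zeta)^2}\,d\zeta\,d\omega,\]
over two nested large circles. (Their integration variables are $-1/\omega$ and $-\omega$, respectively.) Taking $\zeta$ on the outer circle, the $\zeta$-integral equals $2\pi i\,f(\psi(\omega))P(\omega)$. So the variance is $(\pi i)^{-1}\oint gP=\|P\|^2$, by Lemma \ref{lem:contour}.

The gradient of $\Tr f(S)$ in the underlying standard Gaussian variables is bounded by a polynomial in the three norms above. By the Gaussian Poincar\'e inequality in $L^4$, the centered fourth moment of $\Tr f(S)$ is bounded. Hence we may center at the mean, and the variance converges.

(b) We have $\partial_{\lambda_j}\Tr f(S)=\lambda_j^{-1}(Sf'(S))_{jj}$. The matrix $R$ is orthogonally invariant, and its limiting spectral law has $S$-transform $(1-\gamma_2-\gamma_2u)/(1+\gamma_1u)$. By \cite[Theorem 4.4]{FSW21}, for large $|z|$ each diagonal entry of $(z-S)^{-1}$ is almost surely approximated by the conditional expectation of its free counterpart onto the algebra of $\Lambda$. By multiplicative subordination \cite{Bia98}, this gives
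\[\big(S(z-S)^{-1}\big)_{jj}-\frac{\lambda_j}{\omega(z)-\lambda_j} \to 0\]
for any sequence $j=j(p)$, where $\omega(z)$ is the inverse of $\psi$ near infinity. Therefore
\[\partial_{\lambda_j}\Tr f(S)=\frac{1}{2\pi i}\oint \frac{f'(z)\,dz}{\omega(z)-\lambda_j}+o(1)
=\frac{1}{2\pi i}\oint \frac{(f \circ \psi)'(\omega)}{\omega-\lambda_j}\,d\omega+o(1)=P(\lambda_j)+o(1).\]
The moment bounds allow us to take expectations.
\end{proof}

\subsection{Approximation of the scores}

\begin{proposition}\label{prop:score}
Suppose $j=j(p)$ and $\lambda_j \to x \in D$. Then for every real polynomial $P$,
\[\limsup_{p \to \infty} \E_\lambda\Big[\big(s_j-T(P)+\E_\lambda T(P)\big)^2\Big] \leq \|P-\sk_x\|^2.\]
\end{proposition}
\begin{proof}
Let $v=\E_\lambda s_j^2$. We claim that $\limsup v \leq K(x,x)$. Adding $ip^{-10}$ to the $i$th smallest root gives a vector $\widetilde{\lambda}$ that satisfies the separation condition of Theorem \ref{thm:analytic}. For the underlying Gaussian data, the likelihood ratio of $\widetilde{\lambda}$ to $\lambda$ is $1+O(p^{-8})$ in $L^4$. The scores $\dot{s}_j$ at these two points have $L^8$-norms $O(\sqrt{p})$ and differ by $O(p^{-8})$ in $L^8$.

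Take for $T$ the score $s_j$ at $\lambda$, which has $L^8$-norm $O(\sqrt{p})$ by Jensen's inequality. By H\"older's inequality, at the point $\widetilde{\lambda}$ we have $h_j=v+o(1)$ and $\Var(T) \leq v+o(1)$. Suppose $v \geq K(x,x)+\eta$ along a subsequence, for some $\eta>0$. Apply Theorem \ref{thm:analytic} at $\widetilde{\lambda}$ to $T/\sqrt{\Var(T)}$, and then apply Theorem \ref{thm:kernel}(a). Along a further subsequence, this gives $\sqrt{v} \leq F(x)+o(1) \leq \sqrt{K(x,x)}+o(1)$, which is a contradiction. The claim follows.

The expectation in the proposition equals $v-2\partial_{\lambda_j}\E_\lambda T(P)+\Var_\lambda T(P)$. By the claim and Lemma \ref{lem:LSS}, its limit superior is at most $K(x,x)-2P(x)+\|P\|^2$. This equals $\|P-\sk_x\|^2$ by (\ref{eq:riesz}).
\end{proof}

\subsection{Likelihood ratios}

\begin{proof}[Proof of Theorem \ref{thm:LAN}]
Let $\delta=\lambda'-\lambda$ and $\lambda(t)=\lambda+t\delta$ for $t \in [0,1]$. Write $\P_t$ and $\E_t$ for the corresponding law and expectation. For any sequence $t=t(p)$, the roots $\lambda(t)$ satisfy Assumption \ref{a:asymp} with the same $H$. So Lemma \ref{lem:LSS} and Proposition \ref{prop:score} hold uniformly in $t$.

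Fix $\eta \in (0,1)$. Below, $C$ does not depend on $\eta$. By continuity of $x \mapsto \sk_x$, we may choose real polynomials $P^x$ for $x \in \mathcal{A}$, measurable in $x$ and finite in number, such that $\|P^x-\sk_x\| \leq \eta$. Summing over indices with $\delta_j \neq 0$, define
\[Q_t=\sum_j \delta_jP^{\lambda_j(t)}, \qquad \sq_t=\sum_j \delta_j\sk_{\lambda_j(t)}, \qquad a_t=T(Q_t)-\E_tT(Q_t).\]
Then $\|\sq_t\| \leq C$ and $\|Q_t-\sq_t\| \leq C\eta$. For fixed $\eta$, the polynomials $Q_t$ lie in a bounded subset of a finite-dimensional space.

Let $Z_t=d\P_t/d\P_0$. Then $\partial_tZ_t=Z_t\,s(t)$, where $s(t)=\sum_j \delta_js_j$ is computed at $\lambda(t)$. Proposition \ref{prop:score} and compactness of $\mathcal{A}$ give
\begin{equation}\label{eq:scoreerr}
\sup_t \E_t|s(t)-a_t| \leq C\eta+o(1).
\end{equation}
Lemma \ref{lem:LSS}(b) and (\ref{eq:riesz}) give, uniformly in $t$,
\begin{equation}\label{eq:shift}
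\E_tT(Q_t)-\E_0T(Q_t)=\int_0^t \langle Q_t,\sq_u \rangle\,du+o(1).
\end{equation}
Together with Lemma \ref{lem:LSS}(a), this shows that $\E_0|a_t| \leq C+o(1)$.

Set $b_t=\int_0^t a_u\,du$. For $\Theta>0$, let $\mathcal{E}$ be the event $\{\int_0^1|a_t|\,dt \leq \Theta\}$, so that $\P_0[\mathcal{E}^c] \leq C/\Theta+o(1)$. Since $\partial_t(e^{-b_t}Z_t)=e^{-b_t}Z_t(s(t)-a_t)$, the bound (\ref{eq:scoreerr}) yields
\[\E_0\big[\1_{\mathcal{E}}\,|e^{-b_1}Z_1-1|\big] \leq e^\Theta\int_0^1 \E_t|s(t)-a_t|\,dt \leq e^\Theta C\eta+o(1).\]
Let $p \to \infty$, then $\eta \to 0$, and then $\Theta \to \infty$. We conclude that $\log Z_1-b_1 \to 0$ in $\P_0$-probability, in the iterated limit $p \to \infty$, $\eta \to 0$.

It remains to compute $b_1$. Let $\overline{Q}=\int_0^1Q_t\,dt$ and $\sk_\Delta=\int \sk_x\,d\Delta(x)$, so that $\|\sk_\Delta\|^2=\sigma^2$. The measures $\Delta_p$ have bounded total variation and converge weakly on $\mathcal{A}$. Hence
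\[\int_0^1 \sq_t\,dt=\int \sk_x\,d\Delta_p(x) \to \sk_\Delta\]
in norm, and $\|\overline{Q}-\sk_\Delta\| \leq C\eta+o(1)$. By symmetry of the inner product,
\[\int_0^1\!\!\int_0^t \langle Q_t,\sq_u \rangle\,du\,dt=\frac{1}{2}\Big\|\int_0^1\sq_t\,dt\Big\|^2+O(\eta)=\frac{\sigma^2}{2}+O(\eta)+o(1).\]
So (\ref{eq:shift}) gives $b_1=T(\overline{Q})-\E_0T(\overline{Q})-\sigma^2/2+O(\eta)+o(1)$.

Choose real polynomials $f_m$ with $P_{f_m} \to \sk_\Delta$ in $\mathcal{V}$. By Lemma \ref{lem:LSS}(a), the standard deviation of $T(\overline{Q})-T(P_{f_m})$ is at most $\|P_{f_m}-\sk_\Delta\|+C\eta+o(1)$. This proves (\ref{eq:LANapprox}). The Gaussian limit and its joint version follow from (\ref{eq:LANapprox}), Lemma \ref{lem:LSS}(a) and the Cram\'er--Wold device.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spike}]
(a) Apply Theorem \ref{thm:LAN}, where $\Delta$ is Lebesgue measure on $I$ up to sign. On $I \times I$,
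\[K(x,y)=-\frac{1}{2}\,\partial_x\partial_y\log\frac{\varphi(x)-\varphi(y)}{x-y},\]
and integrating gives (\ref{eq:sigma}).

(b) The condition on $x$ is open, so we may take $x$ in the interior of $I$. By Lemma \ref{lem:approx} below, there is a regular measure $G \geq H$ with $x \notin \overline{D_G}$. By Lemma \ref{lem:regular}, the compact set $\overline{D_G} \cup \{\theta_0,\theta_1\}$ has connected complement, and $\theta_0,\theta_1$ lie in different components of it. Take a real, locally constant function near this set that equals $0$ at $\theta_0$ and $1$ at $\theta_1$. Runge's theorem approximates it, together with its derivative, by real polynomials $\bP$.

Given $\eta \in (0,1/2)$, the bound (\ref{eq:supbound}) then provides a polynomial $P=\bP'$ with $\|P\|_H \leq \|P\|_G \leq \eta$ and $\int_{\theta_0}^{\theta_1}P \geq 1-\eta$. By Lemma \ref{lem:LSS}, the means of $T(P)$ under the two laws differ by at least $1-\eta-o(1)$, while both variances are at most $\eta^2+o(1)$. As $\eta$ is arbitrary, Chebyshev's inequality completes the proof.
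\end{proof}

\appendix

\section{The cycle inequality}\label{app:cycle}

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
Both sides are continuous in $T \in L^2(\P_\lambda)$, so we may assume that $T$ is bounded. Then $\mu(\lambda)=\E_\lambda T$ is smooth and symmetric, with $\partial_j\mu=h_j$. Fix a simple word $w$ of length $\ell$. Set $E_a=e_{j_a}e_{j_{a+1}}^\sT+e_{j_{a+1}}e_{j_a}^\sT$ and
\[\Gamma_1(t)=\Lambda+\sum_{a:\,\e_a=0}t_aE_a, \qquad \Gamma_2(t)=\Id+\sum_{a:\,\e_a=1}t_aE_a.\]
We compute the derivative $\partial_{t_1}\cdots\partial_{t_\ell}$ of the mean of $T$ at $t=0$ in two ways.

\emph{Differentiating the roots.} Only the block indexed by $j_1,\ldots,j_\ell$ is perturbed. Modulo the ideal generated by $t_1^2,\ldots,t_\ell^2$, the determinant of $z\Gamma_2(t)-\Gamma_1(t)$ on this block is
\[\prod_a(z-x_a)-2(-z)^{|\e|}\,t_1\cdots t_\ell.\]
For $\ell \geq 3$, the two terms come from the identity permutation and the two orientations of the cycle. Every other nonzero term of the determinant contains a transposition, and hence a square. For $\ell \leq 2$, the formula is checked directly. The roots are simple at $t=0$, so they are analytic in $t$. Modulo the same ideal, they equal
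\[x_a+\frac{2(-x_a)^{|\e|}\,t_1\cdots t_\ell}{\prod_{b \neq a}(x_a-x_b)}.\]
The mean of $T$ is $\mu$ evaluated at the population roots. Its derivative is therefore $2(-1)^{|\e|}h(r_w)$.

\emph{Differentiating the density.} Let $X$ be the data matrix containing the rows of both samples, and let $Z$ be its standardization at $t=0$. Call the rows of the first sample type $0$ and the others type $1$. By the heat equation for Gaussian densities, $\partial_{t_a}$ acts on the density of $X$ as $\sum_i \partial_{X_{ij_a}}\partial_{X_{ij_{a+1}}}$, summed over rows of type $\e_a$. At $t=0$ the entries are independent, and each column $j_a$ is differentiated twice. So the derivative equals $\prod_{a:\,\e_a=0}(x_ax_{a+1})^{-1/2}\,\E[TC_w]$, where
\[C_w=\sum_{i_1,\ldots,i_\ell}\prod_{a=1}^\ell\big(Z_{i_{a-1}j_a}Z_{i_aj_a}-\1\{i_{a-1}=i_a\}\big).\]
Here $i_a$ ranges over rows of type $\e_a$, and $i_0=i_\ell$. Put $\widehat{C}_w=C_w/\prod_a \sqrt{n_{1+\e_a}}$. Equating the two computations gives
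\begin{equation}\label{eq:cycleid}
\E[T\widehat{C}_w]^2=4\,m(w)\,h(r_w)^2.
\end{equation}

\emph{The Gram matrix.} The factors of $C_w$ are centered and depend on distinct columns. Hence $\E C_w=0$, and $\E C_wC_{w'}=0$ unless $w$ and $w'$ have the same set of indices. In that case, apply to each column the identity
\[\E\big[(Z_iZ_k-\delta_{ik})(Z_{i'}Z_{k'}-\delta_{i'k'})\big]=\delta_{ii'}\delta_{kk'}+\delta_{ik'}\delta_{ki'}.\]
Give each column two slots, one for each of its row indices in $C_w$. The edges of $w$ form a perfect matching of these $2\ell$ slots. The word $w'$, together with a choice of one of the two terms above at each column, forms a second perfect matching.

The union of the two matchings is a collection of loops, and the row index is constant along each loop. A loop with $2d$ edges contributes zero unless all its edges have the same type. Otherwise it contributes at most $n^{1-d}$ after normalization. Given $w$ and the second matching, the choice of a starting slot determines the order of the indices in $w'$ and the term chosen at each column. The edge types of $w'$ are then forced. Therefore
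\[\sum_{w'}\big|\E\,\widehat{C}_w\widehat{C}_{w'}\big| \leq 2\ell\sum_{\text{matchings}}n^{\#\text{loops}-\ell}=2\ell\prod_{i=0}^{\ell-1}\Big(1+\frac{2i}{n}\Big) \leq 2\ell\Big(1+\frac{2\ell}{n}\Big)^{\ell}.\]
The equality is the standard count of matchings by loops: matching a given slot closes a loop in one way, and fails to do so in $2\ell-2$ ways.

The right side bounds the operator norm of the Gram matrix of the $\widehat{C}_w$ of length $\ell$. So $\sum_w \E[T\widehat{C}_w]^2$ is at most this bound times the squared norm of the projection of $T$ onto their span. The spans for different $\ell$ are orthogonal to each other and to the constants. Summing over $\ell$ and applying (\ref{eq:cycleid}) proves the theorem.
\end{proof}

\section{Analytic extension}\label{app:analytic}

We construct $F$ by rational interpolation of the values $h_j$ at randomly chosen nodes.

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
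Let $N=\lceil \log^2p \rceil$. For large $p$ and $\ell \leq 2N$, Theorem \ref{thm:cycle} gives $\sum_w m(w)h(r_w)^2 \leq \ell$, summed over simple words of length $\ell$. Suppose $w$ is a random word of length $\ell$ with law $\pi$, and $c$ is a random scalar. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\pi(w)|c|^2 \leq \vartheta^2m(w) \text{ a.s.} \quad \Longrightarrow \quad \E\big[\1\{w \text{ simple}\}\,|c\,h(r_w)|\big] \leq \vartheta\sqrt{\ell}.
\end{equation}
For a concatenation of words we have $r_{ww'}=r_wr_{w'}$ and $m(ww') \asymp m(w)m(w')$, with constants independent of their lengths. Words of length one have $m \asymp 1/p$.

\emph{Step 1: Choice of nodes.} Fix $\omega_0 \in D$. Constants may depend on $\omega_0$. Put
\[v_0(x)=\sqrt{p/n_1}\,x, \qquad v_1(x)=\sqrt{p/n_2}\,|\omega_0|, \qquad d(x)=|\omega_0-x|^2+\eta.\]
If $\gamma_2\omega_0=0$, we use only type $0$ below. Consider the matrix with entries $p^{-1}\sum_j v_\e(\lambda_j)v_{\e'}(\lambda_j)/d(\lambda_j)$. It converges to a matrix with positive entries. For small fixed $\eta>0$, the largest eigenvalue of the limit exceeds $1$, because $\varrho(\omega_0)>1$. Hence its largest eigenvalue $\rho_p$ satisfies $\rho_p \geq q^{-6}$ for a constant $q<1$, and its unit Perron vector $u$ has entries bounded below.

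Starting from $\e_0=0$, draw $(j_a,\e_a)$ given $\e_{a-1}$ with probability
\[\frac{v_{\e_{a-1}}(\lambda_{j_a})\,v_{\e_a}(\lambda_{j_a})\,u_{\e_a}}{p\,\rho_p\,d(\lambda_{j_a})\,u_{\e_{a-1}}}.\]
Each transition probability is at most $C/p$. Let $w_\ell$ be the word formed by the first $\ell$ steps. Its law satisfies
\[\pi(w_\ell) \leq C\rho_p^{-\ell}\,m(w_\ell)\,|\omega_0|^{2|\e|}\Big/\prod_a d(x_a).\]
Choose a disc $U \subset D$ around $\omega_0$ on which $|\omega-x|^2 \leq q^{-2}d(x)$ for all real $x$. If type $1$ is used, require also $|\omega_0|^2 \leq q^{-2}|\omega|^2$ on $U$. For $\omega \in U$, define
\[b_\ell(t)=\prod_{a=1}^\ell \frac{\omega-x_a}{t-x_a}\Big(\frac{t}{\omega}\Big)^{\e_a}=c_\ell\,r_{w_\ell}(t), \qquad c_\ell=\omega^{-|\e|}\prod_{a=1}^\ell(\omega-x_a).\]
Then
\begin{equation}\label{eq:cost}
\pi(w_\ell)\,|c_\ell|^2 \leq Cq^{2\ell}\,m(w_\ell).
\end{equation}

\emph{Step 2: Local interpolants.} Telescoping the product $b_N$, with $b_0=1$, gives
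\begin{equation}\label{eq:newton}
\frac{1-b_N(t)}{t-\omega}=\sum_{\ell=1}^N b_{\ell-1}(t)\,\frac{(x_\ell/\omega)^{\e_\ell}}{t-x_\ell}.
\end{equation}
The $\ell$th term is a bounded multiple of $c_{\ell-1}r_w$, for the word $w=(w_{\ell-1},j_\ell,0)$. By (\ref{eq:cost}), it satisfies the hypothesis of (\ref{eq:CS}) with $\vartheta=Cq^\ell$.

Let $\mathcal{S}$ be the event that $w_N$ is simple, so that $\P[\mathcal{S}] \geq 1-CN^2/p$. On $\mathcal{S}$, let $W(\omega)$ be the result of applying $h$ to (\ref{eq:newton}). Define
\[F_p^U(\omega)=\E[W(\omega) \mid \mathcal{S}].\]
This function is holomorphic on $U$. Summing (\ref{eq:CS}) over $\ell$ shows that $\E[\1_{\mathcal{S}}|W(\omega)|] \leq C$, so it is uniformly bounded.

Suppose $\omega=\lambda_j \in U$. If $j$ occurs in $w_N$, then $b_N \equiv 0$ and $W(\omega)=h_j$. Otherwise,
\[h_j-W(\omega)=h\Big(\frac{b_N(t)}{t-\lambda_j}\Big)=c_N\,h\big(r_{(w_N,j,0)}\big).\]
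As $j$ is fixed, (\ref{eq:CS}) applies here with $\vartheta=C\sqrt{p}\,q^N$. Thus
\begin{equation}\label{eq:interp}
\max_{j:\,\lambda_j \in U}|h_j-F_p^U(\lambda_j)| \leq C\sqrt{pN}\,q^N,
\end{equation}
which is smaller than every negative power of $p$.

\emph{Step 3: Gluing.} Let $U'$ be the disc around a second point of $D$, and let $w_N',b_N',W'$ come from an independent chain for that point. For $\omega \in U \cap U'$, use the identity
\[\frac{1-b_N}{t-\omega}-\frac{1-b_N'}{t-\omega}=b_N'\,\frac{1-b_N}{t-\omega}-b_N\,\frac{1-b_N'}{t-\omega}.\]
Expand the right side by (\ref{eq:newton}). Each term corresponds to a concatenated word of length $N+\ell$. It satisfies the hypothesis of (\ref{eq:CS}) with $\vartheta=Cq^{N+\ell}$, where $q$ is now the larger of the two constants.

Let $\mathcal{S}''$ be the event that all $2N$ indices are distinct. We obtain $\E[\1_{\mathcal{S}''}|W-W'|] \to 0$. On $\mathcal{S}$, we have $\P[\mathcal{S}'' \mid w_N]=1-O(N^2/p)$, so $\E[\1_{\mathcal{S}''}W]=F_p^U(\omega)+o(1)$. The same holds for $W'$. Hence $F_p^U-F_p^{U'} \to 0$ on $U \cap U'$.

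Cover $D$ by countably many such discs. By Montel's theorem and a diagonal argument, along a subsequence all $F_p^U$ converge locally uniformly to one holomorphic function $F$ on $D$. With (\ref{eq:interp}), this proves (a).

\emph{Step 4: The norm bound.} Consider simple words $w$ with fixed length $\ell$ and fixed types, whose nodes converge to points $y_1,\ldots,y_\ell \in D$. These points need not be distinct. By the separation condition, the residues of $r_w$ are $O(p^{10\ell})$. Around each distinct limit point, take a small circle within one disc $U$. By (\ref{eq:interp}), the nodes inside this circle contribute $(2\pi i)^{-1}\oint F_p^Ur_w+o(1)$ to $h(r_w)$. Therefore
\[h(r_w) \to (t^{|\e|}F)[y_1,\ldots,y_\ell],\]
and so the approximation is uniform for nodes in compact subsets of $D$. The empirical measure of $\ell$-tuples of roots with distinct indices converges to $H^{\otimes \ell}$. In Theorem \ref{thm:cycle}, keep finitely many lengths, and insert for each node a continuous cutoff that equals $1$ on $\supp(G)$ and has compact support in $D$. Letting $p \to \infty$, and then removing the restriction on lengths, gives (b).

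Finally, we replace $F(\omega)$ by the average of $F(\omega)$ and $\overline{F(\bar{\omega})}$. This makes $F$ real and preserves (a) and (b).
\end{proof}

\section{The reproducing kernel}\label{app:kernel}

Throughout, $G$ is a nonzero finite measure with compact support in $(0,\infty)$ and $\gamma_2G(\R)<1$. We write $A,B,\psi$ for the functions (\ref{eq:psi}) built from $G$. The function $\varrho_G$ is lower semicontinuous by Fatou's lemma, and it tends to $\gamma_2G(\R)$ at infinity. So $D_G$ is open, bounded and symmetric.

\subsection{Contour representation}

For $\omega,\zeta \notin \supp(G)$, set
\[M_k=\int \frac{x^k\,dG(x)}{(\omega-x)(\zeta-x)}, \qquad
M(\omega,\zeta)=\begin{pmatrix} \gamma_1M_2 & \gamma_1M_1 \\ \gamma_2\omega\zeta M_1 & \gamma_2\omega\zeta M_0 \end{pmatrix}.\]
The matrix $M(\omega,\bar{\omega})$ has the same eigenvalues as (\ref{eq:M}) with $G$ in place of $H$. Partial fractions give
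\begin{gather*}
1-\gamma_1M_2=\frac{\omega A(\omega)-\zeta A(\zeta)}{\omega-\zeta}, \qquad
1-\gamma_2\omega\zeta M_0=\frac{\omega B(\zeta)-\zeta B(\omega)}{\omega-\zeta},\\
\gamma_1\gamma_2M_1^2=-\frac{(A(\omega)-A(\zeta))(B(\omega)-B(\zeta))}{(\omega-\zeta)^2}.
\end{gather*}
Multiplying out,
\begin{equation}\label{eq:det}
\det\big(\Id-M(\omega,\zeta)\big)=B(\omega)B(\zeta)\,\frac{\psi(\omega)-\psi(\zeta)}{\omega-\zeta}.
\end{equation}
If $B(\omega)=0$, then the Cauchy--Schwarz inequality gives $1 \leq \gamma_2G(\R)\,\varrho_G(\omega)$. So $\psi$ is holomorphic at every point outside $D_G \cup \supp(G)$. For non-real $\omega$, taking $\zeta=\bar{\omega}$ gives
\begin{equation}\label{eq:impsi}
\det\big(\Id-M(\omega,\bar{\omega})\big)=|B(\omega)|^2\,\Im\psi(\omega)/\Im\omega.
\end{equation}
The two eigenvalues of (\ref{eq:M}) are always distinct, so $\varrho_G$ is real-analytic outside $\supp(G)$.

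Let $\mathcal{C}$ be a contour that winds once around $\supp(G)$, and on which $\varrho_G<1$. Expanding the trace shows that
\[\Tr M(\omega,\zeta)^\ell=\sum_{\e}\int \frac{(\omega\zeta)^{|\e|}\prod_a \kappa_{\e_a}(x_a,x_{a+1})}{\prod_a(\omega-x_a)(\zeta-x_a)}\,dG^{\otimes \ell}(x).\]
By the Cauchy--Schwarz inequality, this is at most $2(\varrho_G(\omega)\varrho_G(\zeta))^{\ell/2}$ in modulus. Now express the divided differences in (\ref{eq:norm}) by Cauchy's formula. For real $F_1,F_2$ holomorphic on and inside $\mathcal{C}$,
\begin{equation}\label{eq:doublecontour}
\langle F_1,F_2 \rangle_G=\frac{2}{(2\pi i)^2}\oint_{\mathcal{C}}\!\oint_{\mathcal{C}} F_1(\zeta)F_2(\omega)\sum_{\ell \geq 1}\frac{\Tr M(\omega,\zeta)^\ell}{\ell}\,d\zeta\,d\omega.
\end{equation}
In particular, for a constant $C$ depending on $G$ and $\mathcal{C}$,
\begin{equation}\label{eq:supbound}
\|F\|_G \leq C\sup_{\mathcal{C}}|F|.
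\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:contour}]
Apply (\ref{eq:doublecontour}) on large circles. The series equals $-\log\det(\Id-M)$. In (\ref{eq:det}), the factors $B(\omega)$ and $B(\zeta)$ each depend on one variable, so they do not contribute. It therefore suffices to show that
\[-\frac{1}{2\pi i}\oint \bP'(\zeta)\log\frac{\psi(\omega)-\psi(\zeta)}{\omega-\zeta}\,d\zeta=g(\omega).\]
After integrating by parts, the left side is
\[\frac{1}{2\pi i}\oint \bP(\zeta)\left(\frac{\psi'(\zeta)}{\psi(\zeta)-\psi(\omega)}-\frac{1}{\zeta-\omega}\right)d\zeta.\]
The factor in parentheses is holomorphic for large $|\zeta|$, including at $\zeta=\omega$, and it is $O(\zeta^{-2})$. We may thus replace $\bP$ by $f \circ \psi$, and enlarge the circle to enclose $\omega$. The two terms then give $f(\psi(\omega))-\bP(\omega)=g(\omega)$.
\end{proof}

\subsection{Regular measures}

Call $G$ \emph{regular} if $\supp(G) \subset D_G$ and $1$ is a regular value of $\varrho_G$ on $\C \setminus \supp(G)$. Write $K_G$ for the kernel (\ref{eq:K}) of $D_G$.

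\begin{lemma}\label{lem:regular}
Let $G$ be regular. Then $D_G$ is a finite union of Jordan domains with analytic boundaries and disjoint closures, and $\overline{D_G}$ has connected complement. For each $y \in D_G \cap \R$ there is a real function $F_y$, holomorphic near $\overline{D_G}$, such that $F_y(x)=K_G(x,y)$ for $x \in D_G \cap \R$ and
\[\langle F,F_y \rangle_G=F(y)\]
for every real $F$ holomorphic near $\overline{D_G}$.
\end{lemma}
\begin{proof}
The boundary $\partial D_G=\{\varrho_G=1\}$ is a finite union of disjoint analytic Jordan curves, and $\psi$ is real on it by (\ref{eq:impsi}). If $\{\varrho_G<1\}$ had a bounded component, then $\Im\psi$ would vanish there by the maximum principle. This would make $\psi$ constant, which it is not. The first assertion follows. By Runge's theorem and (\ref{eq:supbound}), real functions holomorphic near $\overline{D_G}$ are limits of real polynomials, both uniformly near $\overline{D_G}$ and in $\|\cdot\|_G$.

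Let $\Omega$ be the component containing $y$. Let $\chi$ map $\Omega$ conformally onto the unit disc, with $\chi(y)=0$ and $\chi'(y)>0$. This map is real, and it extends holomorphically past $\partial\Omega$. Define
\begin{equation}\label{eq:Fy}
k=\begin{cases} \chi'(y)\,(\chi+1/\chi) & \text{near } \overline{\Omega},\\ 0 & \text{near the other components,} \end{cases}
\qquad \bF_y(\omega)=\frac{1}{2}\left(k(\omega)-\frac{1}{\omega-y}\right).
\end{equation}
The poles at $y$ cancel, and we set $F_y=\bF_y'$. Taking $\varphi=\chi/(1+\chi^2)$ in (\ref{eq:K}) shows that $F_y(x)=K_G(x,y)$.

It suffices to prove the reproducing property for polynomials $F=P_f$. The function $g$ in (\ref{eq:faber}) is holomorphic near the complement of $D_G$. So Lemma \ref{lem:contour} and polynomial approximation of $F_y$ give
\[\langle P_f,F_y \rangle_G=\frac{1}{\pi i}\oint_{\partial D_G} g\,d\bF_y=\frac{1}{2\pi i}\oint_{\partial\Omega}(f \circ \psi-\bP)\,dk.\]
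Here the term $1/(\omega-y)$ has dropped out, because $g(\omega)/(\omega-y)^2$ is holomorphic outside $D_G$ and is $O(\omega^{-3})$.

On $\partial\Omega$, both $f \circ \psi$ and $k$ take real values, and they take equal values at conjugate points. Conjugation reverses the orientation of $\partial\Omega$, so $\oint(f \circ \psi)\,dk=0$. Since $k$ has a single pole, at $y$ with residue $1$, the remaining term is $(2\pi i)^{-1}\oint P_f\,k\,d\omega=P_f(y)$.
\end{proof}

\subsection{General measures}

\begin{lemma}\label{lem:approx}
There are sequences of regular measures $G_\nu^- \leq H \leq G_\nu^+$ with the following properties.
\begin{enumerate}
\item[(a)] $\overline{D_{G_\nu^-}} \subset D$, and each compact subset of $D$ lies in $D_{G_\nu^-}$ for all large $\nu$.
\item[(b)] $D \subset D_{G_\nu^+}$, and each $\omega \notin \supp(H)$ with $\varrho(\omega)<1$ lies outside $\overline{D_{G_\nu^+}}$ for all large $\nu$.
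\end{enumerate}
\end{lemma}
\begin{proof}
By Sard's theorem, for a given $G$ the regular value condition holds for $tG$ for almost every admissible $t>0$. We choose the factors $t_\nu$ below accordingly.

(a) Partition a bounded interval containing $\supp(H)$ into intervals of length $1/\nu$. Keep those of $H$-mass at least $\nu^{-3/2}$. Let $G_\nu^-$ be $t_\nu$ times the restriction of $H$ to their union, where $t_\nu<1$ and $t_\nu \to 1$. The discarded mass is $O(\nu^{-1/2})$. On the closure of each kept interval, $\varrho_{G_\nu^-} \geq c\sqrt{\nu}$. So $G_\nu^-$ is regular for large $\nu$.

Since $\varrho \geq \varrho_{G_\nu^-}/t_\nu$, we have $\overline{D_{G_\nu^-}} \subset D$. If $\omega_\nu \to \omega \in D$, then $\liminf \varrho_{G_\nu^-}(\omega_\nu)>1$. To see this, add a small constant to the denominator in (\ref{eq:M}) and use the weak convergence $G_\nu^- \to H$. This proves the claim about compact subsets.

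(b) Let $G_\nu^+=t_\nu(H+\nu^{-1}\mathrm{Leb}_\nu)$, where $t_\nu \downarrow 1$ and $\mathrm{Leb}_\nu$ is Lebesgue measure on the closed $1/\nu$-neighborhood of $\supp(H)$. On that neighborhood $\varrho_{G_\nu^+}=\infty$, so $G_\nu^+$ is regular for large $\nu$. Moreover, $\varrho_{G_\nu^+} \geq \varrho$ everywhere, and $\varrho_{G_\nu^+} \to \varrho$ outside $\supp(H)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:geometry}]
Only simple connectivity remains to be shown. Any loop in $D$ lies in some $D_{G_\nu^-} \subset D$, where it is contractible by Lemma \ref{lem:regular}.
\end{proof}

\begin{lemma}\label{lem:continuity}
For $x,y \in D \cap \R$, we have $K_{G_\nu^\pm}(x,y) \to K(x,y)$.
\end{lemma}
\begin{proof}
Let $X_t$ be planar Brownian motion started at $\omega \in D \cap \C^+$, and let $\tau$ be its exit time from this set. Put $u_y(\zeta)=\Im\zeta/|\zeta-y|^2$. Formula (\ref{eq:Fy}) defines a bounded holomorphic function $\bF_y$ on $D$ itself, with $\bF_y'(x)=K(x,y)$. Its imaginary part vanishes on $D \cap \R$. It has boundary values $u_y/2$ on $\partial D$, because $|\chi| \to 1$ there. Hence
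\[\Im\bF_y(\omega)=\tfrac{1}{2}\,\E_\omega[u_y(X_\tau)].\]
The same formula holds for the regions $D_{G_\nu^\pm}$, with exit times $\tau_\nu^\pm$.

Lemma \ref{lem:approx}(a) gives $\tau_\nu^- \to \tau$. For the outer regions, $\tau_\nu^+ \geq \tau$, with equality if $X_\tau \in \R$. If $X_\tau \in \C^+$, then $\varrho(X_\tau)=1$. Near that point, (\ref{eq:impsi}) shows that $\varrho<1$ exactly where $\Im\psi_H>0$. After time $\tau$, the process $\Im\psi_H(X_t)$ is a time-changed Brownian motion started at $0$, so it takes positive values immediately. By Lemma \ref{lem:approx}(b), $\tau_\nu^+ \to \tau$ almost surely.

All these regions contain a fixed disc around $y$ for large $\nu$, so the exit values of $u_y$ are uniformly bounded. By dominated convergence, the corresponding harmonic functions converge to $\Im\bF_y$. They are uniformly bounded and vanish on $\R$ near $x$. By reflection, their normal derivatives at $x$ converge as well, and these derivatives are $K_{G_\nu^\pm}(x,y)$.
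\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Let $G$ be regular, with $x_1,\ldots,x_m \in D_G$. By Lemma \ref{lem:regular}, the functional $F \mapsto \sum_i c_iF(x_i)$ is represented in $\langle \cdot,\cdot \rangle_G$ by $\sum_i c_iF_{x_i}$. This element is a limit of polynomials, and its squared norm is $\varsigma_G^2=\sum_{i,j}c_ic_jK_G(x_i,x_j)$. By Lemma \ref{lem:continuity}, $\varsigma_{G_\nu^\pm}^2 \to \varsigma^2$, so $\varsigma^2 \geq 0$.

For (a), the function $F$ is holomorphic near $\overline{D_{G_\nu^-}}$, and $\|F\|_{G_\nu^-} \leq 1$. Hence $|\sum_i c_iF(x_i)| \leq \varsigma_{G_\nu^-} \to \varsigma$.

For (b), the upper bound follows from (a), since the norm is increasing in the measure. For the same reason $\|P\|_H \leq \|P\|_{G_\nu^+}$, so the supremum is at least $\varsigma_{G_\nu^+}$, which tends to $\varsigma$.
\end{proof}

\begin{thebibliography}{PWBM18}

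\bibitem[BBP05]{BBP05} J.~Baik, G.~Ben Arous, and S.~P\'ech\'e. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} 33 (2005).

\bibitem[Bha46]{Bha46} A.~Bhattacharyya. On some analogues of the amount of information and their use in statistical estimation. \emph{Sankhy\=a} 8 (1946).

\bibitem[Bia97]{Bia97} P.~Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46 (1997).

\bibitem[Bia98]{Bia98} P.~Biane. Processes with free increments. \emph{Math. Z.} 227 (1998).

\bibitem[BM18]{BM18} D.~Banerjee and Z.~Ma. Asymptotic normality and analysis of variance of log-likelihood ratios in spiked random matrix models. arXiv preprint, 2018.

\bibitem[BS04]{BS04} Z.~D.~Bai and J.~W.~Silverstein. CLT for linear spectral statistics of large-dimensional sample covariance matrices. \emph{Ann. Probab.} 32 (2004).

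\bibitem[BY12]{BY12} Z.~D.~Bai and J.~Yao. On sample eigenvalues in a generalized spiked population model. \emph{J. Multivariate Anal.} 106 (2012).

\bibitem[Dob17]{Dob17} E.~Dobriban. Sharp detection in PCA under correlations: all eigenvalues matter. \emph{Ann. Statist.} 45 (2017).

\bibitem[FJ19]{FJ19} Z.~Fan and I.~M.~Johnstone. Eigenvalue distributions of variance components estimators in high-dimensional random effects models. \emph{Ann. Statist.} 47 (2019).

\bibitem[FSW21]{FSW21} Z.~Fan, Y.~Sun, and Z.~Wang. Principal components in linear mixed models with general bulk. \emph{Ann. Statist.} 49 (2021). Numbering follows arXiv:1903.09592.

\bibitem[GZ02]{GZ02} A.~Guionnet and O.~Zeitouni. Large deviations asymptotics for spherical integrals. \emph{J. Funct. Anal.} 188 (2002).

\bibitem[HPT26]{HPT26} P.~R.~Hansen, W.~Ploberger, and C.~Tong. Local optimality and rigidity of Frobenius tests for dense high-dimensional covariance alternatives. arXiv:2609.27200, 2026.

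\bibitem[Jam64]{Jam64} A.~T.~James. Distributions of matrix variates and latent roots derived from normal samples. \emph{Ann. Math. Statist.} 35 (1964).

\bibitem[Jan95]{Jan95} S.~Janson. Random regular graphs: asymptotic distributions and contiguity. \emph{Combin. Probab. Comput.} 4 (1995).

\bibitem[JO20]{JO20} I.~M.~Johnstone and A.~Onatski. Testing in high-dimensional spiked models. \emph{Ann. Statist.} 48 (2020).

\bibitem[Joh01]{Joh01} I.~M.~Johnstone. On the distribution of the largest eigenvalue in principal components analysis. \emph{Ann. Statist.} 29 (2001).

\bibitem[KV17]{KV17} W.~Kong and G.~Valiant. Spectrum estimation from samples. \emph{Ann. Statist.} 45 (2017).

\bibitem[LSW03]{LSW03} G.~Lawler, O.~Schramm, and W.~Werner. Conformal restriction: the chordal case. \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem[OMH13]{OMH13} A.~Onatski, M.~J.~Moreira, and M.~Hallin. Asymptotic power of sphericity tests for high-dimensional data. \emph{Ann. Statist.} 41 (2013).

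\bibitem[OMH14]{OMH14} A.~Onatski, M.~J.~Moreira, and M.~Hallin. Signal detection in high dimension: the multispiked case. \emph{Ann. Statist.} 42 (2014).

\bibitem[OR99]{OR99} J.~Ott and D.~Rabinowitz. A principal-components approach based on heritability for combining phenotype information. \emph{Hum. Hered.} 49 (1999).

\bibitem[PWBM18]{PWBM18} A.~Perry, A.~S.~Wein, A.~S.~Bandeira, and A.~Moitra. Optimality and sub-optimality of PCA I: Spiked random matrix models. \emph{Ann. Statist.} 46 (2018).

\bibitem[vdV98]{vdV98} A.~W.~van der Vaart. \emph{Asymptotic Statistics}. Cambridge University Press, 1998.

\bibitem[XJ26]{XJ26} R.~Xie and I.~M.~Johnstone. Nonparametric shrinkage estimation of high-dimensional variance component matrices. arXiv:2610.33431, 2026.

\bibitem[ZBY17]{ZBY17} S.~Zheng, Z.~D.~Bai, and J.~Yao. CLT for eigenvalue statistics of large-dimensional general Fisher matrices with applications. \emph{Bernoulli} 23 (2017).

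\end{thebibliography}

\end{document}
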